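\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\crcle}{\mathbb{S}^1}
\newcommand{\Sphere}{\mathbb{S}^3}
\newcommand{\std}{\xi_{\mathrm{std}}}
\DeclareMathOperator{\ms}{MS}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\EH}{EH}

\begin{document}
\title{Minimal genus Seifert surfaces for strongly quasipositive links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bennequin inequality is sharp for a link if and only if the link is strongly quasipositive. If such a link is non-split, every one of its minimal genus Seifert surfaces is given by a positive band word with the minimal number of strands.
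\end{abstract}

\tableofcontents

\section{Introduction}

The minimal genus Seifert surfaces for an oriented link $L$ form the vertices of its Kakimizu complex $\ms(L)$. Ideally, each of them would be visible in a smallest possible presentation of $L$. For one class of links, a result of this kind was announced by Hirasawa and Sakuma and proved by Banks.

\begin{theorem}[\cite{HSa} Theorem 1.1, \cite{Ba}]\label{bankstheorem}
If $D$ is a reduced, special alternating diagram of a prime link $L$, then each minimal genus Seifert surface for $L$ arises from Seifert's algorithm after flyping $D$.
\end{theorem}

The same papers show that this fails for alternating links that are not special. Now a special alternating link is, up to reflection, positive. We will see that a weak form of positivity is enough to make every minimal genus Seifert surface visible, provided diagrams are replaced by braids.

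Seifert surfaces may be disconnected but have no closed components. \textit{Minimal genus} means that the Euler characteristic takes its largest value, $\chi(L)$. Isotopies are ambient isotopies of $\Sphere$, and may move the link. The braid index of $L$ is denoted $b(L)$.

\begin{definition}[\cite{Ru1}, \cite{Ru2}]
A \textit{band word} with $n$ strands is a word in the braids
\[
\sigma_{ij}=(\sigma_i\cdots\sigma_{j-2})\,\sigma_{j-1}\,(\sigma_i\cdots\sigma_{j-2})^{-1},\qquad 1\leq i<j\leq n,
\]
and their inverses. Its closure bounds a \textit{braided surface}, made of $n$ parallel discs and a positive or negative half-twisted band for each letter. The word is \textit{positive} if no inverses occur. A surface isotopic to the braided surface of a positive band word is \textit{quasipositive}, and its boundary is \textit{strongly quasipositive}.
\end{definition}

A closed braid with $n$ strands and writhe $w$ has self-linking number $\slk=w-n$. Write $\SL(L)$ for the maximum of $\slk$ over closed braids, or equivalently transverse links, representing $L$. Bennequin \cite{Be} proved that $\SL(L)\leq-\chi(L)$.

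\begin{definition}[\cite{IK2}, \cite{HIK}]
The \textit{defect} of $L$ is $\delta(L)=\frac12(-\chi(L)-\SL(L))$. Call $L$ \textit{sharp} if $\delta(L)=0$.
\end{definition}

Strongly quasipositive links, and in particular positive links, are sharp. Our main result is the following counterpart of Theorem \ref{bankstheorem}.

\begin{theorem}\label{maintheorem}
Let $L$ be a non-split, sharp link. Then every minimal genus Seifert surface for $L$ is isotopic to the braided surface of a positive band word with $b(L)$ strands.
\end{theorem}

Part of the argument applies to all links. For a Seifert surface $R$, let $\nu(R)$ be the least number of negative bands in a braided surface isotopic to $R$.

\begin{theorem}\label{defecttheorem}
If $R$ is a minimal genus Seifert surface for any link $L$, then $\delta(L)\leq\nu(R)\leq2\delta(L)$.
\end{theorem}

\begin{corollary}\label{sharpcorollary}
For any link $L$, the following are equivalent.
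\begin{itemize}
\item[(1)] $L$ is sharp.
\item[(2)] $L$ is strongly quasipositive.
\item[(3)] Every minimal genus Seifert surface for $L$ is quasipositive.
\end{itemize}
\end{corollary}

The implication $(1)\Rightarrow(2)$ is a well-known conjecture (see \cite{IK2}, \cite{HIK}). It was known for fibred links, by Hedden \cite{He} and Etnyre and Van Horn-Morris \cite{EV}. Ito and Kawamuro \cite{IK2} proved it for braids with large fractional Dehn twist coefficient, and Feller, Lewark and Lobb \cite{FLL} for knots whose genus is realised by Seifert's algorithm. We know of no earlier proof of (3), even for positive links.

Theorem \ref{maintheorem} also shows that a non-split, strongly quasipositive link is the closure of a positive band word with the minimal number of strands. Hayden \cite{Ha1} proved the corresponding statement for quasipositive braids. For links in general, Hirasawa and Stoimenow \cite{HSt} showed that there need not be any minimal genus braided surface with $b(L)$ strands. Our bound on the number of strands gives an algorithm to decide whether a non-split link is strongly quasipositive.

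Two stronger statements are not proved here. Our results concern smooth link types, and we do not claim that a given transverse link with $\slk=-\chi$ is \textit{transversely} isotopic to the closure of a positive band word. Also, when $\delta(L)>0$ it is conjectured in \cite{IK2}, \cite{HIK} that $\delta(L)$ negative bands suffice, and we obtain this only up to a factor of two.

For a sharp link, the only obstruction to quasipositivity of a convex minimal genus Seifert surface is a collection of annuli in its negative region. Rather than trying to remove these by moving the surface, we change the contact structure near each annulus. There are two ways to do so, and a linear relation due to Honda, Kazez and Mati\'c shows that one of them is tight. That relation is the subject of Section \ref{hkmsection}, and the annuli are removed in Section \ref{convexsection}. Section \ref{braidsection} converts the result into a braided surface and proves Theorem \ref{defecttheorem}. Theorem \ref{maintheorem} is proved in Section \ref{strandsection}, and the algorithm is given in Section \ref{listsection}.

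\section{The paper of Honda--Kazez--Mati\'c}\label{hkmsection}

Contact structures will be positive and co-oriented. The standard structure $\std$ on $\Sphere$ is given on $\mathbb{R}^3$, in cylindrical coordinates, by $dz+r^2d\theta$. By Eliashberg \cite{El}, every tight contact structure on $\Sphere$ is isotopic to $\std$.

Let $D$ be a disc, let $V=D\times\crcle$, and let $y$ be the coordinate on $\crcle$.

\begin{definition}
A contact structure on $V$ is \textit{invariant} if it is the kernel of $f\,dy+\eta$, for a function $f$ and a 1--form $\eta$ on $D$. With $D$ suitably oriented, the contact condition reads
\begin{equation}\label{contactcondition}
f\,d\eta+\eta\wedge df>0.
\end{equation}
In particular $0$ is a regular value of $f$. We require $f^{-1}(0)$ to consist of arcs transverse to $\partial D$, and call it the \textit{chord diagram} of the contact structure.
\end{definition}

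The chord diagram is the dividing set of each meridian disc. The torus $\partial V$ is convex, with one longitudinal dividing curve for each endpoint of a chord.

\begin{lemma}\label{extensionlemma}
Let $f_0\,dy+\eta_0$ define an invariant contact structure. Let $f$ be a function on $D$ that equals $f_0$ near $\partial D$, has $0$ as a regular value, and vanishes on no closed curve. Then there is a 1--form $\eta$, equal to $\eta_0$ near $\partial D$, that satisfies \eqref{contactcondition}.
\end{lemma}
\begin{proof}
Along the chords $f^{-1}(0)$, condition \eqref{contactcondition} says only that $\eta\wedge df>0$. We can therefore choose $\eta$ on a neighbourhood $U$ of the chords and $\partial D$. Away from the chords the condition is $d(\eta/f)>0$.

Remove from $D$ a fixed thin collar of $\partial D$ and the set $\{|f|<\varepsilon\}$. For small $\varepsilon$ this leaves a union of discs $E$ with $\partial E\subset U$. In $\int_{\partial E}\eta/f$, each side of $E$ parallel to a chord contributes a positive term of order $1/\varepsilon$, and the other sides contribute $O(|\log\varepsilon|)$. So the integral is positive for small $\varepsilon$, and $\eta/f$ extends over $E$ as a primitive of a positive area form.
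\end{proof}

Let $p_1,\ldots,p_6$ be points in cyclic order on $\partial D$. There are three ways to join them by three parallel chords:
\[
C_0=\{p_1p_6,\,p_2p_5,\,p_3p_4\},\quad
C_1=\{p_1p_2,\,p_3p_6,\,p_4p_5\},\quad
C_2=\{p_2p_3,\,p_1p_4,\,p_5p_6\}.
\]

A contact structure $\xi$ on a compact 3--manifold $M$ with convex boundary has an invariant $\EH(\xi)$ in the sutured Floer homology $\SFH(-M,-\Gamma)$, where $\Gamma$ is the dividing set of $\partial M$. We take coefficients in $\mathbb{Z}/2$.

\begin{theorem}[\cite{OS}, \cite{HKM1}, \cite{HKM2}]\label{hkmtheorem}
\begin{itemize}
\item[(1)] If $M$ is the complement of a Darboux ball in a closed contact manifold, then $\EH(\xi)$ is the Ozsv\'ath--Szab\'o invariant of that manifold. It is non-zero for $\std$, and is zero for overtwisted structures.
\item[(2)] Let $M'$ lie in the interior of $M$, and suppose each component of $M\setminus M'$ meets $\partial M$. A contact structure $\zeta$ with convex boundary on the closure of $M\setminus M'$ induces a linear map $\Phi\colon\SFH(-M',-\Gamma')\to\SFH(-M,-\Gamma)$. For every contact structure $\xi'$ on $M'$ that matches $\zeta$ along $\partial M'$, we have $\Phi(\EH(\xi'))=\EH(\xi'\cup\zeta)$.
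\item[(3)] If $\xi_0,\xi_1,\xi_2$ are invariant contact structures on $V$ that agree near $\partial V$ and have chord diagrams $C_0,C_1,C_2$, then $\EH(\xi_0)=\EH(\xi_1)+\EH(\xi_2)$.
\end{itemize}
\end{theorem}

Part (2) is \cite{HKM2} Theorem 1.1; see also \cite{JZ}. Part (3) is proved in \cite{HKM2} Section 7, and is the basic case of the \textit{bypass relation} of \cite{Mat}. Massot \cite{Mas} used it to show that certain contact invariants vanish. We use it in the opposite direction.

\begin{proposition}\label{exchangeprop}
Let $V\subset\Sphere$ be a solid torus on which $\std$ is invariant, with chord diagram $C_0$. For $i=1,2$, let $\xi_i$ be a contact structure on $\Sphere$ that equals $\std$ outside $V$ and near $\partial V$, and is invariant on $V$ with chord diagram $C_i$. Then at least one of $\xi_1,\xi_2$ is isotopic to $\std$.
\end{proposition}
\begin{proof}
Let $M$ be the complement of a Darboux ball disjoint from $V$, and take $M'=V$. Applying $\Phi$ to the relation in Theorem \ref{hkmtheorem}(3) gives
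\[
\EH(\xi_1|_M)+\EH(\xi_2|_M)=\EH(\std|_M)\neq0.
\]
Hence some $\xi_i$ is tight, and Eliashberg's theorem applies.
\end{proof}

\section{Convex form}\label{convexsection}

\subsection{Definition}

Let $R$ be a minimal genus Seifert surface for a link $L$. By a \textit{model} on $R$ we mean a pair consisting of a 1--form $\lambda$ and a function $u$ with $u\,d\lambda+\lambda\wedge du>0$. This says that $\lambda+u\,dt$ is a contact form on $R\times\mathbb{R}$. A model has a singular foliation $\ker\lambda$ and a \textit{dividing set} $\Gamma=u^{-1}(0)$, which cuts $R$ into $R_{\pm}=\{\pm u\geq0\}$.

If $R$ lies in a contact manifold and its characteristic foliation is that of a model, then a neighbourhood of $R$ is contactomorphic to a neighbourhood of $R\times\{0\}$, and $R$ is \textit{convex} with dividing set $\Gamma$. Our convex surfaces will have Legendrian boundary with a standard collar, and $\Gamma$ will meet every component of $\partial R$.

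A model is \textit{standard along} a simple closed curve $c\subset R_+$ if $c$ has a neighbourhood $N=[-\varepsilon,\varepsilon]\times\crcle$, with coordinates $x,y$, on which
\[
\lambda+u\,dt=\sin x\,dy+\cos x\,dt.
\]
We use the following facts (\cite{Gi}, \cite{Ho} Section 3).
\begin{itemize}
\item[(C1)] If $\partial R$ is Legendrian and the contact planes twist negatively relative to $R$ along each component of it, then $R$ can be perturbed to be convex.
\item[(C2)] A convex surface can be isotoped, fixing its boundary, to have the foliation of any other model with the same dividing set and the same boundary collar.
\item[(C3)] In a tight contact manifold, no closed curve of $\Gamma$ bounds a disc in $R$.
\item[(C4)] Let $\Lambda$ be a graph in the interior of $R$, transverse to $\Gamma$, such that every component of $R\setminus\Lambda$ meets $\Gamma$. Then some model with dividing set $\Gamma$ makes $\Lambda$ Legendrian. If $\Lambda$ is a simple closed curve in $R_+$, the model can be taken to be standard along it.
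\item[(C5)] The twisting of the contact planes relative to $R$, along a Legendrian closed curve or an edge between singular points, is $-\frac12$ times the number of its intersections with $\Gamma$. Thus $\tb(\partial R)=-a$, where $a$ is the number of arcs in $\Gamma$. Also $\rot(\partial R)=\chi(R_+)-\chi(R_-)$.
\end{itemize}

\begin{definition}
Say that $R\subset(\Sphere,\std)$ is in \textit{convex form} if it is convex as above and $\tb(\partial R)-\rot(\partial R)=\SL(L)$. A \textit{fold} is a component of $R_-$ that is an annulus disjoint from $\partial R$.
\end{definition}

For a component $X$ of $R_-$, let $a(X)$ be the number of arcs of $\Gamma$ in $\partial X$, and set $\delta(X)=a(X)-\chi(X)$.

\begin{lemma}\label{countlemma}
The surface $R$ can be isotoped into convex form. In any convex form, $\delta(X)\geq0$ for each component $X$ of $R_-$, and $\sum_X\delta(X)=\delta(L)$. If $X$ is disjoint from $\partial R$ and is not a fold, then $\delta(X)\geq1$.
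\end{lemma}
\begin{proof}
Take a Legendrian approximation to a transverse representative of $L$ with $\slk=\SL(L)$. Negative stabilisation preserves $\tb-\rot$, so we can arrange that (C1) applies.

In a convex form, $\chi(R)=\chi(R_+)+\chi(R_-)-a$. By (C5),
\[
2\delta(L)=-\chi(R)+a+\chi(R_+)-\chi(R_-)=2a-2\chi(R_-).
\]
If $X$ meets $\partial R$ then $a(X)\geq1\geq\chi(X)$. Otherwise $\delta(X)=-\chi(X)$, and $X$ is not a disc by (C3).
\end{proof}

So if $L$ is sharp then $R_-$ consists of folds and of half-discs along $\partial R$. Sharp surfaces are studied from this point of view in \cite{EV}.

\subsection{Adding and removing folds}

\begin{lemma}\label{modellemma}
Take a model with dividing set $\Gamma'$ that is standard along $c$. On the annulus $N$, replace $\lambda$ by $f(x)\,dy+g(x)\,dx$, where $f=\sin x$ and $g=0$ near $\partial N$. Suppose $f$ has exactly $2k+1$ zeros, all simple. Then $u$ can be changed on $N$ to give a model whose dividing set is $\Gamma'$ together with the boundaries of $k$ folds parallel to $c$.
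\end{lemma}
\begin{proof}
Choose $\varphi(x)$ with $\varphi'>0$ that equals $x$ near $-\varepsilon$, equals $x+2k\pi$ near $\varepsilon$, and is a multiple of $\pi$ exactly at the zeros of $f$. Then $f=\rho\sin\varphi$ for a smooth, positive function $\rho$. Set $u=\rho\cos\varphi$. On $N$ we have $u\,d\lambda+\lambda\wedge du=\rho^2\varphi'\,dx\wedge dy$, and $u$ is negative on $k$ annuli.
\end{proof}

By (C5), adding or deleting folds does not change $\tb(\partial R)$ or $\rot(\partial R)$. Folds are easy to add, as in \cite{Ho}.

\begin{lemma}\label{foldlemma}
Let $R$ be in convex form, and let $c\subset R_+$ be a simple closed curve such that every component of $R\setminus c$ meets $\Gamma$. Then $R$ is isotopic to a surface in convex form whose dividing set differs by the addition of a fold along $c$.
\end{lemma}
\begin{proof}
By (C4) and (C2), we may assume the model is standard along $c$. The annulus $N$ is the product of $\crcle$ with a segment of the line $t=0$ in the $(x,t)$--plane. Replace this segment by a nearby S-shaped arc that crosses the line $x=0$ three times, and apply Lemma \ref{modellemma} with $k=1$.
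\end{proof}

The converse is the key step.

\begin{lemma}\label{unfoldlemma}
Let $R$ be in convex form, let $A$ be a fold with core $c$, and let $\Gamma'=\Gamma\setminus\partial A$. Suppose every component of $R\setminus c$ meets $\Gamma'$. Then $R$ is isotopic to a surface in convex form with dividing set $\Gamma'$.
\end{lemma}
\begin{proof}
By (C4), there is a model with dividing set $\Gamma'$ that is standard along $c$. Cut it open along $c$ and insert $[0,2\pi]\times\crcle$, with the form $\sin x\,dy+\cos x\,dt$. After an isotopy, this is a model with dividing set $\Gamma$. By (C2) we may assume that it gives the characteristic foliation of $R$. Thus $R$ contains an annulus $N'=[-\varepsilon,2\pi+\varepsilon]\times\crcle$ near which
\[
\std=\ker(\sin x\,dy+\cos x\,dt).
\]

Let $D$ be a thin ellipse in the $(x,t)$--plane with major axis $\gamma=[-\varepsilon,2\pi+\varepsilon]\times\{0\}$. The solid torus $V=D\times\crcle$ meets $R$ in $N'=\gamma\times\crcle$. On $V$ the structure $\std$ is invariant, and its chords lie on the lines $x=0,\pi,2\pi$. Label their endpoints so that $p_1,p_2,p_3$ lie on one side of $\gamma$ and $p_4,p_5,p_6$ on the other. The chord diagram is then $C_0$.

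Each of $C_1,C_2$ has only one chord joining $\{p_1,p_2,p_3\}$ to $\{p_4,p_5,p_6\}$, so can be drawn to cross $\gamma$ exactly once. Choose $f_i$ to vanish transversely along this copy of $C_i$ and to equal $\sin x$ near $\partial D$. Lemma \ref{extensionlemma} gives contact structures $\xi_1,\xi_2$ as in Proposition \ref{exchangeprop}.

Consider the characteristic foliation of the same surface $R$ in $(\Sphere,\xi_i)$. It is unchanged outside $N'$. On $N'$ it is the kernel of a form $f(x)\,dy+g(x)\,dx$, where $f=f_i|_{\gamma}$ has a single, simple zero. By Lemma \ref{modellemma} with $k=0$, the surface $R$ is convex in $(\Sphere,\xi_i)$, with dividing set $\Gamma'$.

For at least one $i$, an isotopy of $\Sphere$ takes $\xi_i$ to $\std$. It takes $R$ to the required surface.
\end{proof}

\begin{proposition}\label{nofoldsprop}
Every minimal genus Seifert surface is isotopic to one in convex form with no folds.
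\end{proposition}
\begin{proof}
Take a convex form with as few folds as possible, and suppose it has a fold $A$, with core $c$. Lemma \ref{unfoldlemma} cannot apply, so some component $Q$ of $R\setminus c$ is disjoint from $\Gamma\setminus\partial A$. Then $Q$ is disjoint from $\partial R$. Since $R$ has no closed components, $c$ is separating, and its other side meets $\partial R$. The closure of $Q\setminus A$ is a component of $R_+$ with a single boundary curve. By (C3) it has positive genus, so it contains a non-separating curve $c'$.

Add a fold along $c'$, using Lemma \ref{foldlemma}. Now Lemma \ref{unfoldlemma} removes $A$. As $c'$ is non-separating, Lemma \ref{unfoldlemma} then removes the new fold as well. We have reduced the number of folds, which is a contradiction.
\end{proof}

\section{Putting surfaces into braided form}\label{braidsection}

\subsection{Ribbons in the complement of a braid}

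Closed braids will wind around the $z$--axis. The half-planes on which $\theta$ is constant are the \textit{pages}. A surface in general position meets the axis transversely, in points called \textit{vertices}, and has finitely many tangencies with pages, which are non-degenerate and lie in distinct pages. The pages cut out a singular foliation on the surface. A vertex has the sign of the intersection. A saddle tangency is positive if the normal to the surface points in the direction of increasing $\theta$, and negative otherwise. Leaves are oriented away from positive vertices.

\begin{definition}
A spine of a Seifert surface is \textit{positive} if its vertices are positive vertices of the foliation, and each of its edges consists of the two separatrices that run into a positive saddle.
\end{definition}

A thin neighbourhood of a positive spine consists of a disc at each vertex and a positive band along each edge. So a surface with a positive spine having $n$ vertices is isotopic to the braided surface of a positive band word with $n$ strands.

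A Legendrian graph $\Lambda$ has a \textit{ribbon}. This is an oriented surface with spine $\Lambda$ that is positively tangent to $\std$ along $\Lambda$, and whose boundary is a transverse link with $\slk=-\chi(\Lambda)$ (see \cite{Et}, \cite{BI}). Baader and Ishikawa \cite{BI}, following Rudolph \cite{Ru2}, showed that ribbons are quasipositive; see also \cite{Ha2}. We need to know that their construction can be carried out without moving a given braid.

\begin{lemma}\label{ribbonlemma}
Let $\beta$ be a closed braid, possibly empty, that is positively transverse to $\std$. Let $\Lambda$ be a Legendrian graph disjoint from $\beta$. Then a thin ribbon of $\Lambda$ can be isotoped, in the complement of $\beta$, so that a subdivision of $\Lambda$ becomes a positive spine.
\end{lemma}
\begin{proof}
Let $\Pi$ be the map from $\mathbb{R}^3$ to the plane given in polar coordinates by $\Pi(r,\theta,z)=(r,\theta-z)$. Its fibres are the flow lines of $Z=\partial_\theta+\partial_z$. A graph on which $\Pi$ is locally injective has a \textit{blackboard ribbon}, obtained by lifting a neighbourhood of its image and co-orienting it by $Z$. An isotopy of graphs along which $\Pi$ stays locally injective carries the blackboard ribbon with it. Since $Z$ is positively transverse to $\std$, the ribbon of $\Lambda$ is its blackboard ribbon.

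By a small contact isotopy fixing $\beta$, make $\Lambda$ disjoint from the axis and make the projection of $\Lambda\cup\beta$ to the $(\theta,z)$--cylinder generic. Call the vertices of $\Lambda$ and the cusps of its projection \textit{nodes}, and call the arcs between them \textit{branches}. A branch has slope $dz/d\theta=-r^2$, while $\beta$ has slope greater than $-r^2$. Of two strands at a crossing, or two branches leaving a node in the same direction, call the one with larger $r$ \textit{outer}. It follows that an outer strand belonging to $\Lambda$ has more negative slope than the inner strand.

Approximate the projection of each branch by a fine descending staircase that begins and ends with a horizontal step. At each crossing whose outer strand belongs to $\Lambda$, give this strand a vertical step through the crossing. If the inner strand also belongs to $\Lambda$, give it a horizontal step there. Of two branches leaving a node in the same direction, give the outer one the shorter first step. By the comparison of slopes, this can be done so that no horizontal step is crossed by a strand closer to the axis. We may also assume that the vertical steps lie in distinct pages, and that horizontal steps lie at different heights unless they share a node.

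Slide $\Lambda$ a short distance along the flow lines of $Z$ until it projects to these staircases. This does not change its image under $\Pi$, and takes place in a flow box around the ribbon that is disjoint from $\beta$.

The graph now consists of vertical steps, each in a page, and horizontal pieces $Y$, each an arc or a star centred at a node. Shrink each $Y$ towards the axis by a homothety of its horizontal plane, joining the ends of $Y$ to their original positions by the radial segments that they trace out. The region swept out misses $\beta$ and the rest of the graph, by the choice of staircases. The radial segments do not cross the shrunken copy of $Y$, because outer branches have shorter first steps. Local injectivity of $\Pi$ is preserved throughout. Finally, collapse each shrunken $Y$ to a point of the axis, which does not change the ribbon.

Each edge now lies in its own page. It runs radially out from the axis, along a vertical step, and radially back. We may take the blackboard ribbon to be horizontal near the axis, so that its vertices are positive. Along an edge, we may take it to be the kernel of a form $d\theta\cdot p+\omega$, where $p\geq0$, the form $\omega$ is conormal to the edge within the page, and $\omega$ is a positive multiple of $dz$ near both ends. The edge runs outwards at one end and inwards at the other, so $\omega$ changes side. Choose it to do so once, at a point of the vertical step, where $p>0$. This point is a positive saddle and is the only tangency along the edge.
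\end{proof}

\subsection{Counting negative bands}

\begin{proposition}\label{spineprop}
Let $R$ be a minimal genus Seifert surface for $L$. Then there is a Legendrian graph $\Lambda$ such that $R$ is isotopic to the ribbon of $\Lambda$ with a right-handed full twist inserted in each of at most $2\delta(L)$ edges.
\end{proposition}
\begin{proof}
By Proposition \ref{nofoldsprop}, put $R$ into convex form with no folds. Let $X$ be a component of $R_-$. If $X$ meets $\partial R$, then it deformation retracts onto the union of $X\cap\Gamma$ and $\delta(X)$ disjoint arcs. Otherwise, the same holds with $\delta(X)+1$ arcs after we remove an open disc from $X$. In this case $\delta(X)+1\leq2\delta(X)$, by Lemma \ref{countlemma}. So at most $2\delta(L)$ arcs are used in total.

Extend these arcs to a spine of $R_+$. The result is a spine for $R$ with some discs removed, and by deleting edges we obtain a spine $\Lambda$ of $R$. All vertices of $\Lambda$ lie in $R_+$. At most $2\delta(L)$ edges meet $\Gamma$, and each of these meets it twice.

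Each component of $R\setminus\Lambda$ is a collar of a boundary component, so meets $\Gamma$. By (C4) and (C2) we may make $\Lambda$ Legendrian, with its vertices at positive singular points. By (C5), the contact planes twist by $-1$ relative to $R$ along the edges that meet $\Gamma$, and by $0$ along the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defecttheorem}]
The boundary of a braided surface $F$ with $m$ negative bands has $\slk=-\chi(F)-2m$. This gives $\nu(R)\geq\delta(L)$.

For the other inequality, take $\Lambda$ from Proposition \ref{spineprop}. Lemma \ref{ribbonlemma}, with $\beta$ empty, makes its ribbon a braided surface with positive bands, in which each edge of $\Lambda$ runs over at least one band. Inserting a right-handed full twist in a positive band turns it into a negative band.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharpcorollary}]
Theorem \ref{defecttheorem} gives $(1)\Rightarrow(3)$, and $(3)\Rightarrow(2)$ is clear. If $L$ bounds a quasipositive surface $F$, then $\SL(L)\geq-\chi(F)\geq-\chi(L)$, so $L$ is sharp.
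\end{proof}

\section{Reducing the number of strands}\label{strandsection}

Throughout this section $L$ is a non-split, sharp link, and $R$ is a minimal genus Seifert surface for $L$. Theorem \ref{maintheorem} is clear for the unknot, so we assume $L$ is not the unknot. Then $R$ is incompressible and has no disc components.

\subsection{A minimal braid on the boundary}

The generalised Jones conjecture was proved by Dynnikov and Prasolov \cite{DP} and by LaFountain and Menasco \cite{LM}. We use the following result from the second proof. The deduction we make from it is similar to one in \cite{Ha1}.

\begin{theorem}[\cite{LM} Proposition 1.1 and Section 3]\label{lmtheorem}
Let $\beta_1,\beta_2$ be closed braids of the same oriented link type. Then $\beta_1$ can be positively stabilised, and $\beta_2$ negatively stabilised, in such a way that braid isotopies, exchange moves and destabilisations take the results to two closed braids with the same number of strands and the same writhe.
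\end{theorem}

\begin{corollary}\label{minimalbraidcor}
A transverse representative of $L$ with $\slk=\SL(L)$ is transversely isotopic to a closed braid with $b(L)$ strands.
\end{corollary}
\begin{proof}
By \cite{Be}, we may take the representative to be a closed braid $\beta_1$. Let $\beta_2$ have $b(L)$ strands and writhe $w_2$. Apply Theorem \ref{lmtheorem}, and say the final braids have $n$ strands and writhe $w$.

A negative destabilisation increases $\slk$, so none is applied on the side of $\beta_1$. The remaining moves on that side are transverse isotopies. Thus $w-n=\SL(L)\geq w_2-b(L)$. None of the moves on the side of $\beta_2$ increases the sum of the writhe and the number of strands, so $w+n\leq w_2+b(L)$. Hence $n\leq b(L)$.
\end{proof}

Call a surface in general position \textit{tiled} if its boundary is a closed braid and its foliation has no closed leaves. All its tangencies are then saddles. Each regular leaf runs from a positive vertex to either a negative vertex or the boundary, and the surface is cut along such leaves into \textit{tiles}, each containing one saddle.

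\begin{definition}
Let $\mathcal{P}$ be the set of tiled surfaces isotopic to $R$ that have a positive spine, and whose boundary has $b(L)$ strands and $\slk=-\chi(L)$.
\end{definition}

\begin{lemma}\label{nonemptylemma}
The set $\mathcal{P}$ is not empty.
\end{lemma}
\begin{proof}
By Proposition \ref{spineprop}, we may assume $R$ is the ribbon of a Legendrian graph $\Lambda$. Then $\partial R$ is transverse, with $\slk=-\chi(L)=\SL(L)$. Transverse isotopies extend to ambient contact isotopies. So by Corollary \ref{minimalbraidcor} we may also assume that $\beta=\partial R$ is a closed braid with $b(L)$ strands. Apply Lemma \ref{ribbonlemma} to a thinner ribbon inside $R$, and extend the isotopy to an ambient isotopy fixing $\beta$. Now $R$ has a positive spine. Perturb $R$, away from this spine, into general position.

Closed leaves are removed by the usual procedure (\cite{BF} Section 1). Each step takes a closed leaf, or a separatrix joining a saddle to itself, and replaces the disc it bounds in $R$ with the disc it bounds in its page. The first disc exists because $R$ is incompressible, and the replacement is an isotopy because $L$ is non-split. Such a curve is disjoint from the positive spine. No component of the spine is contained in a subdisc of $R$, since $R$ has no disc components. Hence the spine is unaffected.
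\end{proof}

\subsection{Counting vertices}

Let $F$ be a tiled surface. Write $e_{\pm}$ for the numbers of positive and negative vertices, and $h_{\pm}$ for the numbers of positive and negative saddles. Then $\partial F$ has $e_+-e_-$ strands, and
\[
\chi(F)=e_++e_--h_+-h_-,\qquad \slk(\partial F)=-(e_+-e_-)+(h_+-h_-).
\]
So for $F\in\mathcal{P}$ we have
\begin{equation}\label{counts}
e_+-e_-=b(L),\qquad e_-=h_-.
\end{equation}

Let $G_+$ be the graph formed by the positive vertices and the separatrices running into positive saddles. Let $G_-$ be formed by the negative vertices and the separatrices running out of negative saddles. These graphs are disjoint. Each tile is cut into two triangles by an edge of one of them, so the complement of $G_+\cup G_-\cup\partial F$ is a product, with one end on $G_+$ and the other on $G_-\cup\partial F$.

A vertex is \textit{interior} if no leaf joins it to $\partial F$. Every negative vertex is interior. The saddles joined to a vertex by separatrices are cyclically ordered around it. The following moves are due to Birman and Menasco.

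\begin{proposition}[\cite{BF} Sections 2, 3; see also \cite{IK1}]\label{movesprop}
Let $v$ be an interior vertex of a tiled surface.
\begin{itemize}
\item[(1)] Saddles of both signs occur around $v$.
\item[(2)] Suppose two consecutive saddles around $v$ have the same sign. Then there is an isotopy, through surfaces bounded by closed braids, that changes the foliation only in the hexagon formed by their two tiles. The hexagon is divided along a different diagonal into two tiles of the same sign as before, only one of which meets $v$.
\item[(3)] Suppose there are exactly two saddles around $v$. Then an isotopy, which changes the boundary by at most an exchange move and braid isotopy, collapses their two tiles. This removes $v$ and both saddles, and identifies the two vertices joined to $v$ by regular leaves.
\end{itemize}
\end{proposition}

\begin{lemma}\label{signlemma}
Let $F\in\mathcal{P}$ have as few vertices as possible. Then the signs of the saddles around any interior vertex change at least four times.
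\end{lemma}
\begin{proof}
The moves of Proposition \ref{movesprop} preserve the number of strands and the self-linking number. Move (2) leaves $G_+$ unchanged if the saddles are negative, and slides one edge of $G_+$ over another if they are positive. Move (3) contracts an edge of $G_+$ with distinct endpoints. In each case the regular neighbourhood of $G_+$ in $F$ changes only by an isotopy, so $G_+$ still contains a spine. Thus both moves preserve $\mathcal{P}$.

By (1), the signs around an interior vertex $v$ change at least twice. If they change exactly twice, repeated use of (2) leaves only two saddles around $v$. Then (3) reduces the number of vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Take $F\in\mathcal{P}$ with as few vertices as possible, and let $\Lambda\subseteq G_+$ be a positive spine. It is enough to show that $\Lambda$ has at most $b(L)$ vertices.

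By Lemma \ref{signlemma}, each negative vertex has valence at least two in $G_-$. Since $e_-=h_-$, each has valence exactly two, and no edge of $G_-$ ends on $\partial F$. So $G_-$ is a union of disjoint circles, which lie in the collar $F\setminus\Lambda$. By the product structure, each component of $F\setminus G_-$ deformation retracts onto a component of $G_+$. Lemma \ref{signlemma} also gives the following.
\begin{itemize}
\item[(a)] At each vertex of a circle of $G_-$, a separatrix arrives from a positive saddle on each side of the circle.
\item[(b)] No interior vertex of $G_+$ has valence less than two in $G_+$.
\end{itemize}

Suppose a circle of $G_-$ bounds a disc in $F$. An innermost such disc contains a component of $G_+$ that is a tree. Leaves cannot cross the circle, so all vertices of this tree are interior. This contradicts (b). Hence every circle $\gamma$ of $G_-$ is parallel to $\partial F$.

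Let $U_\gamma$ be the component of $F\setminus G_-$ adjacent to $\gamma$ on the side away from $\Lambda$. It is an annulus, so $G_+\cap U_\gamma$ is a cycle $C_\gamma$ with trees attached. All vertices between $\gamma$ and $C_\gamma$ are interior. So by (b), no trees are attached on that side of $C_\gamma$.

By (a), each vertex of $\gamma$ therefore receives a separatrix from a saddle on $C_\gamma$. Each saddle on $C_\gamma$ sends only one separatrix to that side. Thus $C_\gamma$ has at least as many edges, and so at least as many vertices, as $\gamma$ has vertices.

The annuli $U_\gamma$ are disjoint from each other and from $\Lambda$. Summing over $\gamma$, at least $e_-$ positive vertices lie outside $\Lambda$. By \eqref{counts}, $\Lambda$ has at most $e_+-e_-=b(L)$ vertices.
\end{proof}

\section{The vertices of $\ms(L)$}\label{listsection}

Like Theorem \ref{bankstheorem}, Theorem \ref{maintheorem} confines all the minimal genus Seifert surfaces for a link to an explicit finite list, up to isotopy of $\Sphere$.

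\begin{corollary}
Let $L$ be a non-split, strongly quasipositive link, for example a non-split positive link. Then the vertices of $\ms(L)$ fall into at most $\binom{b(L)}{2}^{b(L)-\chi(L)}$ orbits under the orientation-preserving diffeomorphisms of $(\Sphere,L)$.
\end{corollary}
\begin{proof}
The band words given by Theorem \ref{maintheorem} have $b(L)-\chi(L)$ letters.
\end{proof}

\begin{corollary}
Let $L$ be a non-split link with a diagram that has $c$ crossings and $s$ Seifert circles. Then $L$ is strongly quasipositive if and only if it is the closure of a positive band word with at most $s$ strands and at most $c$ letters. Consequently there is an algorithm that decides whether $L$ is strongly quasipositive and, if it is, computes $b(L)$.
\end{corollary}
\begin{proof}
We have $b(L)\leq s$ by Yamada \cite{Ya}, and $\chi(L)\geq s-c$ by Seifert's algorithm. So if $L$ is strongly quasipositive, the word given by Theorem \ref{maintheorem} has $b(L)-\chi(L)\leq c$ letters. There are finitely many words within these bounds, and equivalence of oriented links is decidable \cite{Mv}. The least number of strands among those that represent $L$ is $b(L)$.
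\end{proof}

\end{document}
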